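\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}

\title{The corner term in the entanglement entropy of lattice Dirac fermions on polygonal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider free fermions on a planar lattice whose Fermi surface consists of finitely many Dirac points, as in graphene. For a polygon $\Pi$ with integer vertices, the von Neumann entropy of the ground state restricted to $L\Pi$ is $\alpha L-a\log L+\gamma+o(1)$. The coefficient $a$ is a sum, over corners and Dirac points, of a single positive function of the angle which does not depend on the lattice model. This proves the corner law predicted by Casini, Huerta and Leitao.

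We obtain the logarithmic term for R\'enyi entropies of every order $n>0$, and the constant term for $n>1/2$.
\end{abstract}

\section{Introduction}

Let $\hat\Gamma$ be a function on $(\bR/2\pi\bZ)^2$ whose values are Hermitian $N\times N$ matrices with $\hat\Gamma(k)^2=1$. Let $\Gamma$ be the operator on $\ell^2(\bZ^2;\bC^N)$ of convolution with
\[
\Gamma(x)=(2\pi)^{-2}\int\hat\Gamma(k)e^{\ii k\cdot x}\dd k .
\]
When $\hat\Gamma$ is the sign of a Bloch Hamiltonian, $P=(1-\Gamma)/2$ is the Fermi projection, which determines the ground state. For finite $A\subset\bZ^2$, let $p_l$ be the eigenvalues of the compression $P_A$ of $P$ to $A$. The R\'enyi and von Neumann entropies of the ground state restricted to $A$ are \cite{Pes}
\[
S_n(A)=\sum_l\frac{\log\big(p_l^n+(1-p_l)^n\big)}{1-n},\qquad
S_1(A)=-\sum_l\big[p_l\log p_l+(1-p_l)\log(1-p_l)\big].
\]

We assume that $\hat\Gamma$ is smooth except at $m\ge1$ distinct \emph{Dirac points} $k_1,\dots,k_m$. This means that for each $\nu$ there are an invertible real $2\times2$ matrix $M_\nu$, an isometry $W_\nu:\bC^2\to\bC^N$ and a constant matrix $Z_\nu$ such that
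\begin{equation}\label{eq:Dirac}
\Big|\partial_q^{\mathbf b}\Big(\hat\Gamma(k_\nu+q)-Z_\nu-W_\nu\frac{\sigma\cdot M_\nu q}{|M_\nu q|}W_\nu^*\Big)\Big|\le C_{\mathbf b}|q|^{1-|\mathbf b|}
\end{equation}
for all multi-indices $\mathbf b$ and small $q\ne0$. Here $\sigma\cdot q=q_1\sigma_1+q_2\sigma_2$, and the $\sigma_i$ are the Pauli matrices.

The assumption holds for the sign of any smooth two-band Hamiltonian $\sum_{i=1}^3d_i(k)\sigma_i$ such that $d$ has a zero and its differential has rank two at every zero. Graphene is the case $d_1+\ii d_2=1+e^{\ii k\cdot e_1}+e^{\ii k\cdot e_2}$, $d_3=0$, which has two Dirac points.

By a \emph{polygon} we mean a bounded open set $\Pi\subset\bR^2$ whose boundary is a finite union of disjoint simple polygonal curves, with $\Pi$ on exactly one side of each. Edges are oriented so that $\Pi$ lies on their left. The main result is the following.

\begin{theorem}\label{thm:main}
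Let $\Pi$ be a polygon with vertices in $\bZ^2$, and let $n>0$ and $\delta>0$. As the integer $L$ tends to infinity,
\begin{equation}\label{eq:main}
\begin{split}
S_n(L\Pi\cap\bZ^2)={}&L\sum_e\alpha_n(e)|e|-\log L\sum_{\nu=1}^m\sum_v a_n\big(\theta_\nu(v)\big)\\
&+\gamma_n(\Pi)+O\big((\log L)^{1-2n+\delta}\big),
\end{split}
\end{equation}
where
\begin{enumerate}
\item $e$ runs over the edges of $\Pi$, and $\alpha_n(e)$ depends only on $\Gamma$ and the direction of $e$;
\item $v$ runs over the corners of $\Pi$, and $\theta_\nu(v)$ is the interior angle of $M_\nu^{-T}\Pi$ at the image of $v$; the function $a_n$ depends on neither $\Gamma$ nor $\Pi$, and $a_n(\theta)=a_n(2\pi-\theta)$;
\item $a_1(\theta)>0$ for all $\theta\ne\pi$;
\item for $n>1/2$, in any integer combination of polygons whose corners cancel up to translation, the corresponding combination of the constants $\gamma_n$ depends on $\Gamma$ only through $M_1,\dots,M_m$; for $n\le1/2$ we set $\gamma_n=0$;
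\item for integer $n\ge2$ the error is $O(L^{-\kappa})$ for some $\kappa>0$.
\end{enumerate}
\end{theorem}

The function $a_n$ is defined in \eqref{eq:b}, \eqref{eq:a} and \eqref{eq:ah} from the two-point function of the continuum massless Dirac field. For graphene, $\theta_\nu(v)$ is the ordinary angle in the regular honeycomb embedding, so each corner contributes $-2a_n(\theta)\log L$. Point~4 shows, for instance, that the mutual information of two dilated polygons with disjoint closures converges to a limit which depends only on the polygons and the Dirac cones.

The error in \eqref{eq:main} is $o(\log L)$ for every $n>0$, and it is $O((\log L)^{-1+\delta})$ for the von Neumann entropy. Its form comes from an analytic continuation in Section~\ref{sec:end}, and we do not expect it to be optimal.

\medskip
Logarithmic corner terms in the entropy of two-dimensional critical systems were predicted by Fradkin and Moore \cite{FM} and by Casini and Huerta \cite{CH}. Casini, Huerta and Leitao \cite{CHL} computed the coefficient for the Dirac field by the replica method in the continuum. Corner coefficients have since been studied extensively as universal data of a critical point \cite{BMW}, and lattice numerics support the prediction \cite{Hel}. The analogous term in the variance of the particle number is an explicit double integral \cite{HLM,ESW}.

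Rigorous results are much more complete on either side of the Dirac case. For a Fermi surface of codimension one, the leading term is of order $L\log L$ \cite{LSS}. For translation-invariant operators with rapidly decaying kernels, corners contribute only a constant \cite{Pfi}. For regularized continuum Dirac operators, area laws and bounds of that order are proved in \cite{FLS,BM}.

The closest result we know is that of Bollmann \cite{Bol}, who treats the regularized massless Dirac operator on cubes in any dimension. He expands traces of analytic functions up to an error $O(\log L)$, and identifies the logarithmic term for polynomials of degree at most three. To our knowledge, the logarithmic term had not been established for any of the entropies, on the lattice or in the continuum.

\medskip
The proof adapts the scheme used by Greenblatt \cite{Gre} for the determinant of the discrete Laplacian on a polygon, which in turn builds on Kac \cite{Kac}; see also \cite{IK}. One writes the logarithm of a determinant as a sum over loops and splits the loops by size. Short loops see only a half-plane or a wedge, while long loops can be replaced by continuum loops.

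Here the loop weights are complex, and we control the expansion only for small values of a spectral parameter $u$. The entropy involves arbitrarily large $u$. To bridge this gap we prove a remainder bound of order $(1+|u|)^p\log L$, for every $p>0$, and then continue the expansion analytically with an explicit rate. Passing from determinants to entropies by a contour integral is familiar from \cite{JK}. The use of Schatten quasi-norms for non-smooth test functions follows \cite{Sob,LSS}, and the idea of deriving the sign of a corner term from strong subadditivity appears in \cite{HT}.

Section~\ref{sec:det} introduces the determinants and loops, and Section~\ref{sec:cut} proves the remainder bound. Section~\ref{sec:ref} treats continuum loops and defines the corner coefficients. Section~\ref{sec:long} compares long lattice loops with continuum loops, and Section~\ref{sec:disc} adds the short ones. Section~\ref{sec:end} completes the proof.

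\medskip
Theorem~\ref{thm:main} has the following limitations.
\begin{enumerate}
\item Integer vertices make the lattice periodic along each edge. We use this to show that the boundary term is exactly linear in $L$.
\item We treat free fermions in two dimensions. The corresponding predictions for bosons and for interacting models are not addressed.
\item We prove positivity of $a_n$ only for $n=1$. We do not derive from our formula the differential equations used in \cite{CHL} to evaluate the coefficient.
\end{enumerate}

\section{Entropies, determinants, and loops}\label{sec:det}

Constants $C,c>0$ may depend on $\Gamma$, $\Pi$ and parameters declared fixed. They never depend on $L$, $u$, the loop length $2j$ or a cutoff scale. Powers of $j$ are absorbed into $C^j$.

For $\Omega\subset\bR^2$, let $\ind_\Omega$ be the projection onto functions supported in $\Omega\cap\bZ^2$. For bounded $\Omega$ and $A=\Omega\cap\bZ^2$, put
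\[
K_\Omega=\ind_{\bR^2\setminus\Omega}\,\Gamma\,\ind_\Omega,\qquad V_\Omega=K_\Omega^*K_\Omega=4P_A(1-P_A).
\]
The second identity follows from $\Gamma^2=1$. For a finite-rank contraction $K$, with $\lambda_l\in[0,1]$ the eigenvalues of $K^*K$, define
\[
F_K(u)=\log\det(1+uK^*K)=\sum_l\log(1+u\lambda_l),\qquad G_K(u)=uF_K'(u).
\]
Both functions are holomorphic on $\bC\setminus(-\infty,-1]$. We write $G_L$ for $G_K$ when $K=K_{L\Pi}$.

Call a function $h$ with $h(0)=0$ \emph{regular} if it is holomorphic near $[0,1]$. Say that it has \emph{order} $\mu>0$ if it is holomorphic on an open set containing $(0,1]$ and a slit disc $\{0<|\zeta|<\zeta_0,\ |\arg\zeta|<\pi\}$, and $|h(\zeta)|\le C|\zeta|^\mu$ on that slit disc. Cauchy's formula, applied to each eigenvalue, gives
\begin{equation}\label{eq:contour}
\Tr h(V_{L\Pi})=-\frac1{2\pi\ii}\oint h(\zeta)\,G_L(-1/\zeta)\,\frac{\dd\zeta}\zeta .
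\end{equation}
The contour is the boundary of $[-\eta,1+\eta]\times[-\eta,\eta]$ for regular $h$, and of $[0,1+\eta]\times[-\eta,\eta]$ for $h$ of order $\mu$. In both cases $\eta>0$ is small and fixed.

We will prove the following statement.

\begin{theorem}\label{thm:h}
If $h$ has order $\mu$, then $\Tr h(V_{L\Pi})$ has an expansion of the form \eqref{eq:main}, with $\mu$ in place of $n$ and with coefficients $\alpha_h,a_h,\gamma_h$ satisfying points 1, 2 and 4. If $h$ is regular, the same holds with a constant term as in point~4 and an error $O(L^{-\kappa})$.
\end{theorem}

To see that this covers the entropies, substitute $p=(1-\sqrt{1-\zeta})/2$ in the summand defining $S_n$. This gives $S_n=\Tr h_n(V)$. The function $h_n$ is even in $\sqrt{1-\zeta}$, so it is holomorphic near $(0,1]$. Near $0$ we have $p=\frac\zeta4(1+O(\zeta))$, and for $n\ne1$
\[
(1-n)h_n=n\log(1-p)+\log\big(1+(p/(1-p))^n\big).
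\]
Thus $h_n$ is the sum of a polynomial vanishing at $0$ and a function of order $n$, and it is regular for integer $n\ge2$. Similarly, $h_1$ has order $\mu$ for every $\mu<1$. So Theorem~\ref{thm:h} implies all of Theorem~\ref{thm:main} except point~3.

A \emph{loop} is a cyclic sequence $\omega=(x_1,\dots,x_{2j})$ of points, with $x_{2j+1}=x_1$. Let $\|\omega\|=\max_l|x_l-x_{l+1}|$, so that $\diam\omega\le j\|\omega\|$. Set $\chi_\Omega(\omega)=1$ if the points lie alternately in $\Omega$ and in its complement, starting with either one, and $\chi_\Omega(\omega)=0$ otherwise. For $|u|<1$,
\begin{equation}\label{eq:loops}
G_L(u)=\sum_{j\ge1}(-1)^{j-1}u^jT_j(L),\qquad
T_j(L)=\Tr V_{L\Pi}^j=\frac12\sum_{\omega\in(\bZ^2)^{2j}}\chi_{L\Pi}(\omega)w(\omega),
\end{equation}
where $w(\omega)=\tr\Gamma(x_1-x_2)\cdots\Gamma(x_{2j}-x_1)$.

The continuum counterpart of $\Gamma(x)$ is the inverse Fourier transform of $\sigma\cdot q/|q|$, which for $x\ne0$ is
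\[
D(x)=\frac{\ii\,\sigma\cdot x}{2\pi|x|^3}.
\]
Put $D_\nu(x)=|\det M_\nu|^{-1}D(M_\nu^{-T}x)$. The following standard estimates are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:kernel}
On $\bZ^2$ we have $\Gamma(x)=\sum_\nu e^{\ii k_\nu\cdot x}\Gamma_\nu(x)$, where the $\Gamma_\nu$ are smooth functions on $\bR^2$ satisfying
\[
|\partial^{\mathbf b}\Gamma_\nu(x)|\le C_{\mathbf b}(1+|x|)^{-2-|\mathbf b|},\qquad
\Gamma_\nu(x)=W_\nu D_\nu(x)W_\nu^*+O(|x|^{-3})\quad(|x|\ge1).
\]
\end{lemma}

\section{Cutting the boundary: bounds for all spectral parameters}\label{sec:cut}

For $\beta\in(\frac12,1)$ and $u_1\in(0,1)$, let
\[
\cD=\{u:\ |\arg(u+u_1)|<\pi/(2\beta)\}.
\]
These sectors exhaust $\bC\setminus(-\infty,-1]$ as $\beta\downarrow\frac12$ and $u_1\uparrow1$. Fix one of them, and fix $p\in(0,1]$.

Write $\|X\|_p^p=\sum_ls_l(X)^p$, where the $s_l$ are the singular values. We use two classical inequalities for finite-rank operators (see \cite{McC} and \cite{Sim} respectively):
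\[
\|X+Y\|_p^p\le\|X\|_p^p+\|Y\|_p^p,\qquad|\det(1+X)|\le\prod_l\big(1+s_l(X)\big).
\]

\begin{lemma}\label{lem:holder}
For finite-rank contractions $K,K'$ and $u\in\cD$,
\[
|G_K(u)-G_{K'}(u)|\le C(1+|u|)^p\|K-K'\|_p^p .
\]
\end{lemma}

\begin{proof}
Choose a larger sector $\cD'$ of the same kind which contains the disc of radius $c(1+|u|)$ about every $u\in\cD$. Let $u\in\cD'$ and $z^2=-u$. For $t\in[-1,1]$ we have
\[
|1+zt|\,|1-zt|=|1+ut^2|\ge c(1+|u|t^2),
\]
and hence $|1+zt|\ge c$.

The operator $\cK=\left(\begin{smallmatrix}0&K^*\\K&0\end{smallmatrix}\right)$ is a self-adjoint contraction, so $\|(1+z\cK)^{-1}\|\le C$. Also $\det(1+z\cK)=\det(1+uK^*K)$. Define $\cK'$ from $K'$ in the same way. Then
\begin{align*}
\Re\big(F_{K'}(u)-F_K(u)\big)&=\log\big|\det\big(1+z(\cK'-\cK)(1+z\cK)^{-1}\big)\big|\\
&\le\sum_l\log\big(1+C|z|s_l(\cK'-\cK)\big)\le C|z|^p\|K-K'\|_p^p .
\end{align*}
Exchanging $K$ and $K'$ gives the matching lower bound. Finally, a holomorphic function on a disc of radius $R$ has derivative at the centre at most $2R^{-1}$ times the supremum of the absolute value of its real part. Apply this to $F_{K'}-F_K$ with $R=c(1+|u|)$.
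\end{proof}

\begin{lemma}\label{lem:sep}
Let $\cV\subset\bR^2$ be finite, and let $X,Y\subset\bZ^2$. Suppose that $X$ lies within distance $R\ge2$ of $\cV$, and that for some $c_0\in(0,1]$
\begin{equation}\label{eq:sep}
|x-y|\ge c_0\dist(x,\cV)\qquad\text{for all }x\in X,\ y\in Y.
\end{equation}
Then $\|\ind_Y\Gamma\ind_X\|_p^p\le C\log R$, where $C$ depends only on $\Gamma$, $p$, $c_0$ and $\#\cV$.
\end{lemma}

\begin{proof}
First let $Q$ be a square of side $r\ge1$ at distance at least $r$ from $Y$. Fix an integer $d>2/p$, and divide $Q$ into $J^2$ equal squares. On each of them replace $\Gamma_\nu(y-x)$ by its Taylor polynomial in $x$ of degree $d-1$, keeping the factor $e^{\ii k_\nu\cdot(y-x)}$.

The resulting operator has rank at most $CJ^2$. By Lemma~\ref{lem:kernel}, the error has kernel at most $C(r/J)^d\dist(y,Q)^{-2-d}$, so its Hilbert--Schmidt norm is at most $CJ^{-d}$. Therefore $s_l(\ind_Y\Gamma\ind_Q)\le Cl^{-d/2}$, and $\|\ind_Y\Gamma\ind_Q\|_p^p\le C$.

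For each dyadic $t\ge10/c_0$, the points of $X$ with $t\le\dist(x,\cV)<2t$ can be covered by a bounded number of disjoint squares of side $c_0t/10$, each containing such a point. By \eqref{eq:sep}, the preceding bound applies to each square. There are $O(\log R)$ relevant values of $t$. The remaining points of $X$ are bounded in number, and contribute a contraction of bounded rank.
\end{proof}

\begin{proposition}\label{prop:apriori}
There are functions $\alpha(e;u)$, holomorphic in $u\in\bC\setminus(-\infty,-1]$ and depending only on $\Gamma$ and the direction of $e$, with the following property. Put $\alpha_\Pi(u)=\sum_e\alpha(e;u)|e|$. For $u\in\cD$ and $L\ge2$,
\[
|\alpha(e;u)|\le C(1+|u|)^p,\qquad|G_L(u)-L\alpha_\Pi(u)|\le C(1+|u|)^p\log L .
\]
\end{proposition}

\begin{proof}
For an oriented segment $e$, let $H_e$ be the open half-plane on its left. Let $R_\tau(e)$ be the open rhombus with diagonal $e$ whose sides have slopes $\pm\tau$ relative to $e$. Put
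\[
K(e)=\ind_{R_\tau(e)\setminus H_e}\,\Gamma\,\ind_{R_\tau(e)\cap H_e}.
\]
Fix $\tau\le1$ so small that the rhombi $R_{3\tau}(e)$ on the edges of $\Pi$ are disjoint, and $\Pi$ coincides with $H_e$ inside $R_{3\tau}(e)$.

We consider three configurations of sets $\Omega,Q$ and segments $e_i$, with $R_i=R_\tau(e_i)$:
\begin{enumerate}
\item[(a)] $\Omega=L\Pi$, $Q=\bR^2$, and the $e_i$ are the edges of $L\Pi$;
\item[(b)] $\Omega=H_e$, $Q=R_\tau(e)$, and $e$ is cut into two segments $e_1,e_2$;
\item[(c)] $\Omega=H_e$, $Q=R_{\tau'}(e)$ for a fixed $\tau'\in(\tau,1]$, and $e_1=e$.
\end{enumerate}
In each case
\begin{equation}\label{eq:cut}
\begin{split}
\ind_{Q\setminus\Omega}\Gamma\ind_{Q\cap\Omega}-\sum_iK(e_i)
={}&\ind_{Q\setminus\Omega}\,\Gamma\,\ind_{(Q\cap\Omega)\setminus\bigcup_iR_i}\\
&+\sum_i\ind_{Q\setminus(\Omega\cup R_i)}\,\Gamma\,\ind_{R_i\cap\Omega}.
\end{split}
\end{equation}

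Every term on the right satisfies \eqref{eq:sep}, with $\cV$ the set of endpoints of the $e_i$ and with $c_0$ depending only on $\tau$. For the first term, the point of $\partial\Omega$ nearest to $x$ lies on some $e_i$, and $x\notin R_i$ implies $\dist(x,e_i)\ge c\dist(x,\cV)$. For the other terms, let $x\in R_i\cap\Omega$, and let $t$ be the distance from the projection of $x$ on $e_i$ to the nearer endpoint. Then $\dist(x,\cV)\le2t$, and the disc of radius $\tau t/2$ about $x$ lies in $\Omega\cup R_i$.

The sum $\sum_iK(e_i)$ is an orthogonal direct sum of contractions, so $G$ is additive over it. By Lemmas~\ref{lem:holder} and~\ref{lem:sep}, replacing $\ind_{Q\setminus\Omega}\Gamma\ind_{Q\cap\Omega}$ by this sum changes $G$ by at most
\[
C(1+|u|)^p\log\big(2+\diam(Q\cap\Omega)\big).
\]

Now let $e$ be a primitive lattice vector, and for $\ell\ge1$ put $g(\ell)=G_{K([0,\ell e])}(u)$. Case (b) and translation invariance give
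\[
|g(\ell+\ell')-g(\ell)-g(\ell')|\le C(1+|u|)^p\log(1+\ell+\ell').
\]
Hence $g^*(\ell)=\lim_{i\to\infty}2^{-i}g(2^i\ell)$ exists locally uniformly in $u$, and
\[
|g^*(\ell)-g(\ell)|\le C(1+|u|)^p\log(1+\ell).
\]
The function $g^*$ is additive in $\ell$, so we may write $g^*(\ell)=\ell|e|\alpha(e;u)$. By case (c), it does not depend on $\tau$. The bound on $\alpha$ follows because $g(1)$ is bounded on $\cD$. Case (a) gives the bound on $G_L$.
\end{proof}

\section{Reference geometries for the continuum loops}\label{sec:ref}

We first record a decomposition that applies to both lattice and continuum loops. Regard each edge as containing its initial point but not its final point. If $I$ is an edge, or a ray obtained by extending an edge, let $H_I$ be the open half-plane on its left and $\pi_I$ the orthogonal projection onto its line. Define
\[
\eta_I(\omega)=\chi_{H_I}(\omega)\,\ind\{\pi_I(x_1)\in I\}.
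\]
For a corner $v$, let $\Omega_v$ be the open wedge which agrees with $\Pi$ near $v$. Let $I_v^\pm$ be the rays obtained by extending the two edges at $v$ away from $v$, and put
\[
\Delta_v=\chi_{\Omega_v}-\eta_{I_v^+}-\eta_{I_v^-}.
\]

If a loop is far from $v$ compared with its diameter, its convex hull meets at most one side of the wedge, and the terms of $\Delta_v$ cancel. So $\Delta_v(\omega)=0$ unless $|x_1-v|\le C\diam\omega$. Near a sufficiently small loop, $\Pi$ agrees with a wedge, a half-plane, the plane or the empty set. It follows that for some $C_0\ge1$
\begin{equation}\label{eq:Kac}
\chi_\Pi(\omega)=\sum_e\eta_e(\omega)+\sum_v\Delta_v(\omega)\qquad\text{if }\diam\omega\le1/C_0 .
\end{equation}
For $L\Pi$ the same identity holds when $\diam\omega\le L/C_0$.

The next lemma provides absolute convergence. It holds for any polygon, whether or not its vertices are in $\bZ^2$. Let $d(x)=\dist(x,\partial\Pi)$ and
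\[
k(x,y)=\big(|x-y|+d(x)+d(y)\big)^{-2}.
\]

\begin{lemma}\label{lem:major}
For $0<\rho\le1$, consider the measure on $(\bR^2)^{2j}$ with density
\[
\ind\{\dist(x_1,\Pi)\le2\}\,\big(|x_1-x_{2j}|+\rho\big)^{-2}\prod_{l=1}^{2j-1}k(x_l,x_{l+1}).
\]
Its total mass is at most $C^j\rho^{-2}$. For $0<\eta\le10$, the set where $\min_ld(x_l)\le\eta$ has mass at most $C^j\rho^{-2}\eta^{1/2}$.
\end{lemma}

\begin{proof}
The boundary lies in finitely many lines, so $\int_{|y-x|\le t}d(y)^{-1/4}\dd y\le Ct^{7/4}$ for all $x$ and $t$. Summing over $t=2^id(x)$, $i\ge0$, gives
\begin{equation}\label{eq:Schur}
\int k(x,y)\,d(y)^{-1/4}\dd y\le C\,d(x)^{-1/4}.
\end{equation}
When $\dist(x_1,\Pi)\le2$ we have
\[
1\le C\,d(x_1)^{-1/4},\qquad\big(|x_1-x_{2j}|+\rho\big)^{-2}\le C\rho^{-2}d(x_{2j})^{-1/4}.
\]
Integrating out $x_{2j},\dots,x_2$ in turn with \eqref{eq:Schur} gives the first bound. For the second, fix $l$ and integrate from both ends towards $x_l$. What remains is $C^j\rho^{-2}\int_{d\le\eta}d^{-1/2}\le C^j\rho^{-2}\eta^{1/2}$.
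\end{proof}

If $x$ and $y$ are on opposite sides of $\partial\Pi$, then $|x-y|^{-2}\le9k(x,y)$. In an alternating loop, every step has an endpoint in $\Pi$. After relabelling, Lemma~\ref{lem:major} therefore bounds the integral of $\prod_l|x_l-x_{l+1}|^{-2}$ over alternating loops with a step of length at least $c\rho$.

Define the complex measure
\[
\fm(\mathrm d\omega)=\tr D(x_1-x_2)\cdots D(x_{2j}-x_1)\dd x_1\cdots\mathrm dx_{2j}.
\]
It is invariant under translations and dilations. It is also invariant under rotations and reflections, since these conjugate $D$ by a constant unitary matrix. For a wedge $\Omega_v$ of angle $\theta$, put
\begin{equation}\label{eq:b}
b_j(\theta)=-\frac1{2\log2}\int_{1\le\|\omega\|<2}\Delta_v\dd\fm .
\end{equation}
Only loops in a bounded region contribute. The integral thus converges absolutely, by Lemma~\ref{lem:major} applied to polygons which agree with the wedge or the half-planes on that region. Passing to the complementary wedge changes $\Delta_v$ only on a null set, so $b_j(\theta)=b_j(2\pi-\theta)$.

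We will need the value of $b_1$. Write a wedge of angle $\theta<\pi$ as $H_1\cap H_2$, and add \eqref{eq:b} for $H_1\cap H_2$ and $H_1\cup H_2$. This gives
\[
b_j(\theta)=\frac1{4\log2}\int_{1\le\|\omega\|<2}\big(\chi_{H_1}+\chi_{H_2}-\chi_{H_1\cap H_2}-\chi_{H_1\cup H_2}\big)\dd\fm .
\]
For $j=1$ the density of $\fm$ is $(2\pi^2)^{-1}|x_1-x_2|^{-4}$. The bracket equals $2$ if one point is in $H_1\setminus H_2$ and the other is in $H_2\setminus H_1$, and it vanishes otherwise. With $\varphi=\pi-\theta$, integrating first at fixed $x_1-x_2$ yields
\begin{equation}\label{eq:b1}
b_1(\theta)=\frac1{2\pi^2}\int_0^\varphi\frac{\sin t\,\sin(\varphi-t)}{\sin\varphi}\dd t=\frac{1+(\pi-\theta)\cot\theta}{4\pi^2}>0 .
\end{equation}
This is the angular dependence known for particle number fluctuations \cite{HLM,ESW}.

To separate short loops from long ones, let $\phi(x)=\min\{1,(2-2|x|)_+\}$ and
\[
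\Theta_\rho(\omega)=\prod_{l=1}^{2j}\phi\big((x_l-x_{l+1})/\rho\big).
\]
Thus $\Theta_\rho=1$ when $\|\omega\|\le\rho/2$, and $\Theta_\rho=0$ when $\|\omega\|\ge\rho$. Let $\fm_\nu$ be defined like $\fm$ with $D_\nu$ in place of $D$, and set
\[
I_j(\rho)=\frac12\sum_\nu\int\chi_\Pi\,(1-\Theta_\rho)\dd\fm_\nu,\qquad
\bar b_j=\sum_\nu\sum_vb_j\big(\theta_\nu(v)\big).
\]

\begin{lemma}\label{lem:cont}
After increasing $C_0$ if necessary,
\[
I_j(\rho)=\frac{\bar e_j}\rho+\bar b_j\log\rho+\bar g_j\qquad\text{for }0<\rho\le\frac1{C_0j}.
\]
The numbers $\bar e_j,\bar g_j$ depend only on $j$, $\Pi$ and the $M_\nu$, and $|\bar e_j|+|\bar b_j|+|\bar g_j|\le C^j$.
\end{lemma}

\begin{proof}
For $\rho'<\rho$, the difference $I_j(\rho')-I_j(\rho)$ is an integral against $\Theta_\rho-\Theta_{\rho'}$, so it involves only loops of diameter at most $j\rho$. In the $\nu$th term, change variables by $M_\nu^{-T}$. This takes $\fm_\nu$ to $\fm$ and $\Pi$ to $M_\nu^{-T}\Pi$. The cutoff becomes $\tilde\Theta(\omega/\rho)$, where $\tilde\Theta$ is translation invariant, equals $1$ for small $\|\omega\|$, and vanishes for large $\|\omega\|$. Now apply \eqref{eq:Kac}.

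By translation invariance, an edge contributes its length times a quantity $J(\rho',\rho)$. This quantity is additive over adjacent intervals of scales, and $J(t\rho',t\rho)=J(\rho',\rho)/t$. Hence it is a constant multiple of $1/\rho'-1/\rho$.

For a corner, placed at the origin, the measure $\Delta_v\fm$ is dilation invariant. In the coordinates $t=\|\omega\|$ and $\omega/t$, it is the product of $\mathrm dt/t$ with a finite complex measure of total mass $-2b_j(\theta)$. Along each ray, $\tilde\Theta(\omega/\rho)-\tilde\Theta(\omega/\rho')$ has integral $\log(\rho/\rho')$ against $\mathrm dt/t$. So the corner contributes $-b_j(\theta)\log(\rho/\rho')$.

This proves the formula. Lemma~\ref{lem:major} gives $|I_j(\rho)|\le C^j\rho^{-2}$. Evaluating at $\rho=2^{-i}/(C_0j)$ for $i=0,1,2$ bounds the three coefficients.
\end{proof}

\section{Long loops: convergence of the discrete and continuous sums}\label{sec:long}

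Let
\[
T_j^r(L)=\frac12\sum_\omega\chi_{L\Pi}(\omega)\Theta_r(\omega)w(\omega)
\]
be the contribution of the short loops to $T_j(L)$.

\begin{proposition}\label{prop:long}
For $1\le r\le L$,
\[
|T_j(L)-T_j^r(L)-I_j(r/L)|\le C^j(L/r)^3L^{-1/4}.
\]
\end{proposition}

\begin{proof}
Put $\eps=1/L$ and $\rho=r/L$, and rescale the lattice to $\eps\bZ^2$. Each point of a loop then carries weight $\eps^2$, and each step carries the kernel $\Gamma^\eps(x)=\eps^{-2}\Gamma(x/\eps)$. By Lemma~\ref{lem:kernel}, for $x\ne0$,
\begin{equation}\label{eq:scaled}
|\Gamma^\eps(x)|\le C|x|^{-2},\qquad
\Gamma^\eps(x)=\sum_\nu e^{\ii k_\nu\cdot x/\eps}\,W_\nu D_\nu(x)W_\nu^*+O(\eps|x|^{-3}).
\end{equation}
Let $x,y$ be lattice points on opposite sides of the boundary, and let $x',y'$ lie in their lattice cells. Then $|\Gamma^\eps(x-y)|\le Ck(x',y')$. If moreover $|x-y|\ge\rho/2$, then $|\Gamma^\eps(x-y)|\le C(|x'-y'|+\rho)^{-2}$. Thus Lemma~\ref{lem:major} bounds the lattice sum as well as the continuum integral.

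Put $\eta=L^{-1/2}$ and $\xi=\eps\lceil L^{1/4}\rceil$. Tile the plane by half-open squares of side $\xi$ which are unions of lattice cells. Call a square \emph{good} if its distance from $\partial\Pi$ is at least $\eta$. A point in any other square is within $4\eta$ of the boundary. By Lemma~\ref{lem:major}, loops with such a point contribute $O(C^j\rho^{-2}L^{-1/4})$ to both the sum and the integral.

Now fix a sequence $Q_1,\dots,Q_{2j}$ of good squares. On their product $\chi_\Pi$ is constant, and we need only consider the case where it equals $1$. Every step then has length at least $2\eta$, and its length varies by at most a bounded factor over the product. In particular, if $1-\Theta_\rho$ is not identically zero there, then one of the steps has length at least $c\rho$ throughout.

Drop the error term in \eqref{eq:scaled}, and replace the factors $D_\nu(x_l-x_{l+1})$ and $1-\Theta_\rho$ by their values at the centres of the squares. Make the same replacements in the integral. The error in each integrand is at most
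\[
C^j\Big(\frac\eps\eta+\frac\xi\eta+\frac\xi\rho\Big)\prod_l|x_l-x_{l+1}|^{-2}.
\]
By Lemma~\ref{lem:major}, these errors total $O(C^j\rho^{-3}L^{-1/4})$.

In the lattice sum, each step now carries a label $\nu_l$, and the points can be summed independently. The point $x_l$ gives the factor
\[
\eps^2\sum_{x\in Q_l\cap\eps\bZ^2}e^{\ii(k_{\nu_l}-k_{\nu_{l-1}})\cdot x/\eps}=
\begin{cases}\xi^2,&\nu_l=\nu_{l-1},\\ O(\eps\xi),&\nu_l\ne\nu_{l-1},\end{cases}
\]
because the Dirac points are distinct modulo $2\pi$. There are at most $m^{2j}$ labellings and $\eps/\xi\le L^{-1/4}$, so the nonconstant ones contribute $O(C^j\rho^{-2}L^{-1/4})$ in total. Since $W_\nu^*W_\nu=1$, the constant labellings give exactly the continuum integral with the same replacements.
\end{proof}

\section{The reference geometry terms on the lattice}\label{sec:disc}

\begin{proposition}\label{prop:moments}
There are numbers $\alpha_j,g_j$, bounded in modulus by $C^j$, such that for all $j,L\ge1$
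\begin{equation}\label{eq:moments}
\big|T_j(L)-\alpha_jL+\bar b_j\log L-g_j-\bar g_j\big|\le C^jL^{-1/4}.
\end{equation}
In an integer combination of polygons whose corners cancel up to translation, the numbers $g_j$ also cancel.
\end{proposition}

\begin{proof}
Suppose $L\ge C_0jr$, and insert \eqref{eq:Kac} in $T_j^r(L)$. An edge of $L\Pi$ is a disjoint union of $L$ lattice translates of the corresponding edge of $\Pi$, and these translations preserve its half-plane. Each wedge of $L\Pi$ is a lattice translate of a wedge of $\Pi$. Consequently
\begin{equation}\label{eq:local}
T_j^r(L)=L\,\mathsf e(r)+\mathsf c(r),
\end{equation}
where $\mathsf e(r)$ and $\mathsf c(r)$ do not depend on $L$. The term $\mathsf c(r)$ is a sum over corners, each summand depending only on the wedge up to translation. Also $\mathsf e(1)=\mathsf c(1)=0$, since every step of an alternating lattice loop has length at least $1$.

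Define
\[
\tilde{\mathsf e}(r)=\mathsf e(r)+\bar e_j/r,\qquad\tilde{\mathsf c}(r)=\mathsf c(r)+\bar b_j\log r .
\]
Adding \eqref{eq:local} to the long-loop contribution from Proposition~\ref{prop:long} and Lemma~\ref{lem:cont}, we find for $L\ge C_0jr$ and $r\ge1$ that
\begin{equation}\label{eq:match}
T_j(L)=L\,\tilde{\mathsf e}(r)+\tilde{\mathsf c}(r)-\bar b_j\log L+\bar g_j+O\big(C^j(L/r)^3L^{-1/4}\big).
\end{equation}

The left side does not depend on $r$. Given $r\le r'\le2r$, compare \eqref{eq:match} at $r$ and $r'$, first with $L=\lceil2C_0jr\rceil$ and then with twice this value. The two resulting equations give
\[
|\tilde{\mathsf e}(r')-\tilde{\mathsf e}(r)|\le C^jr^{-5/4},\qquad|\tilde{\mathsf c}(r')-\tilde{\mathsf c}(r)|\le C^jr^{-1/4}.
\]
Summing over dyadic scales shows that $\tilde{\mathsf e}(r)$ and $\tilde{\mathsf c}(r)$ converge, at these rates, to limits $\alpha_j$ and $g_j$ of modulus at most $C^j$.

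For $L\ge C_0j$, taking $r=L/(C_0j)$ in \eqref{eq:match} proves \eqref{eq:moments}. For $L<C_0j$, every term in \eqref{eq:moments} is at most $C^j$, because $0\le T_j(L)\le CL^2$, so the bound holds after increasing $C$. The last assertion follows because $\tilde{\mathsf c}(r)$ is a sum over corners.
\end{proof}

Summing \eqref{eq:moments} in \eqref{eq:loops}, we obtain $u_0>0$ such that, uniformly for $|u|\le u_0$,
\begin{equation}\label{eq:small}
G_L(u)=L\alpha_\Pi(u)-a_\Pi(u)\log L+\gamma_\Pi(u)+O(L^{-1/4}).
\end{equation}
Here
\[
a_\Pi(u)=\sum_j(-1)^{j-1}\bar b_ju^j,\qquad\gamma_\Pi(u)=\sum_j(-1)^{j-1}(g_j+\bar g_j)u^j .
\]
The coefficient of $L$ is the function $\alpha_\Pi$ of Proposition~\ref{prop:apriori}, since both are the limit of $G_L/L$.

\section{Concluding the proof of Theorem~\ref{thm:main}}\label{sec:end}

We first continue the logarithmic coefficient. By Proposition~\ref{prop:apriori}, the functions $(L\alpha_\Pi-G_L)/\log L$ are locally uniformly bounded on $\bC\setminus(-\infty,-1]$. By \eqref{eq:small}, they converge to $a_\Pi$ near $0$. Vitali's theorem shows that $a_\Pi$ extends holomorphically to the slit plane, with $|a_\Pi(u)|\le C(1+|u|)^p$ on $\cD$.

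To isolate one angle $\theta\in(0,\pi)$, we use the two-band model
\begin{equation}\label{eq:aux}
(d_1,d_2)^T=M\big(\sin(k\cdot e_1),\sin(k\cdot e_2)\big)^T,\qquad d_3=2-\cos(k\cdot e_1)-\cos(k\cdot e_2).
\end{equation}
It has a single Dirac point, with matrix $M$. Choose $M$ so that $-M^{-T}e_1$ and $M^{-T}e_2$ make the angle $\theta$. Let $\Pi_1=(0,2)^2$ and $\Pi_2=(1,3)^2$. For any quantity $X$ attached to polygons, write
\[
[X]=X(\Pi_1)+X(\Pi_2)-X(\Pi_1\cap\Pi_2)-X(\Pi_1\cup\Pi_2).
\]
In this combination the edge terms cancel. So do all corners except those at $(2,1)$ and $(1,2)$, where the transformed intersection has angle $\theta$ and the transformed union has angle $2\pi-\theta$. Hence $[\bar b_j]=-4b_j(\theta)$. It follows that
\begin{equation}\label{eq:a}
a(\theta;u)=\sum_{j\ge1}(-1)^{j-1}b_j(\theta)u^j
\end{equation}
converges near $0$ and extends to the slit plane, with a bound $C(1+|u|)^p$ on $\cD$. The same is true for $2\pi-\theta$. For a general model and polygon, the identity theorem now gives
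\[
a_\Pi(u)=\sum_\nu\sum_va\big(\theta_\nu(v);u\big).
\]

\begin{proof}[Proof of Theorem~\ref{thm:h}]
Put $R_L=G_L-L\alpha_\Pi+a_\Pi\log L$ and $\Lambda=\log L$, with $L\ge2$. We know that
\begin{equation}\label{eq:A}
|R_L(u)|\le C(1+|u|)^p\Lambda\qquad(u\in\cD).
\end{equation}
For $L\le L'\le L^2$ and a sufficiently large constant $C$, the function
\[
f(u)=\frac{R_{L'}(u)-R_L(u)}{C(2+u)^p\Lambda}
\]
satisfies $|f|\le1$ on $\cD$. By \eqref{eq:small}, it also satisfies $|f|\le L^{-1/4}$ on a fixed disc about $0$.

The map $z=(u+u_1)^\beta$ takes $\cD$ conformally onto the right half-plane, and takes $0$ to $z_0=u_1^\beta$. The Green function of the half-plane with pole $z_0$ is
\[
g(z)=\tfrac12\log\big(1+4z_0\Re z/|z-z_0|^2\big).
\]
Apply the maximum principle to $\log|f|+c\Lambda g$ outside a small disc about $z_0$. This gives, throughout $\cD$,
\[
|f(u)|\le e^{-c\Lambda\varpi(u)},\qquad\varpi(u)=\frac{\Re z}{1+|z|^2}.
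\]
Use this bound along $L,L^2,L^4,\dots$, and note that
\[
\sum_{i\ge0}2^i\Lambda\,e^{-c2^i\Lambda\varpi}\le C\varpi^{-1}e^{-c\Lambda\varpi/2}.
\]
We conclude that $R_L$ is a Cauchy sequence, locally uniformly on $\cD$. Its limit is the holomorphic continuation of $\gamma_\Pi$, and
\begin{equation}\label{eq:B}
|R_L(u)-\gamma_\Pi(u)|\le C(1+|u|)^p\,\varpi(u)^{-1}e^{-c\Lambda\varpi(u)}.
\end{equation}

We now insert these estimates in \eqref{eq:contour}. Define
\begin{equation}\label{eq:ah}
a_h(\theta)=-\frac1{2\pi\ii}\oint h(\zeta)\,a(\theta;-1/\zeta)\,\frac{\dd\zeta}\zeta,
\end{equation}
and define $\alpha_h(e)$ from $\alpha(e;u)$ in the same way. For $h$ of order $\mu$, both integrals converge, as we see by taking $p<\mu$. It remains to estimate the integral of $R_L$.

If $h$ is regular, the image of the contour under $u=-1/\zeta$ is a compact subset of a suitable $\cD$. There $\varpi\ge c$, so \eqref{eq:B} gives a constant term and an error $O(L^{-\kappa})$.

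If $h$ has order $\mu$, the image consists of a compact set and two rays on the imaginary axis. It lies in $\cD$ when $\beta$ is close to $1/2$ and $u_1$ is close to $1$. The compact part is treated as before. On the rays put $t=|u|$. Then $\varpi\ge ct^{-\beta}$, and $|h(\zeta)\dd\zeta/\zeta|\le Ct^{-\mu}\dd t/t$. Taking $L=2$ in \eqref{eq:A} and \eqref{eq:B} shows that $|\gamma_\Pi(u)|\le Ct^{p+\beta}$.

If $\mu>1/2$, choose $p+\beta<\mu$. The contour integral of $\gamma_\Pi$ then converges, and defines $\gamma_h(\Pi)$. The error on the rays is at most
\[
C\int_1^\infty t^{p+\beta-\mu}e^{-c\Lambda t^{-\beta}}\frac{\dd t}t\le C\Lambda^{1-(\mu-p)/\beta}.
\]
If $\mu\le1/2$, choose $p<\mu$. By \eqref{eq:A} and \eqref{eq:B}, $|R_L|\le Ct^p\min(\Lambda,t^\beta)$ on the rays, so their whole contribution is at most
\[
C\int_1^\infty t^{p-\mu}\min(\Lambda,t^\beta)\frac{\dd t}t\le C\Lambda^{1-(\mu-p)/\beta}.
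\]
In both cases the exponent tends to $1-2\mu$ as $p\downarrow0$ and $\beta\downarrow1/2$, which gives the stated error.

Points 1 and 2 follow from the definitions. For point 4, take a combination of polygons whose corners cancel. By Proposition~\ref{prop:moments}, the Taylor coefficients at $0$ of the corresponding combination of the $\gamma_\Pi$ involve only the $\bar g_j$. These depend on $\Gamma$ only through the $M_\nu$, and they determine the holomorphic continuation.
\end{proof}

It remains to prove point~3 of Theorem~\ref{thm:main}. By symmetry we may assume $\theta<\pi$, and we work in the model \eqref{eq:aux}. For $0\le p\le1$, direct integration gives
\[
-p\log p-(1-p)\log(1-p)=\int_0^\infty\log\frac{(t+p)(t+1-p)}{t(t+1)}\dd t .
\]
Put $u_t=1/(4t(t+1))$ and $A=\Omega\cap\bZ^2$. Then $S_1(A)=\int_0^\infty F_{K_\Omega}(u_t)\dd t$, where
\[
F_{K_\Omega}(u_t)=\log\det(t+P_A)+\log\det(t+1-P_A)-N\,\#A\,\log\big(t(t+1)\big).
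\]
Koteljanskii's inequality \cite[Section~7.8]{HJ} states that the principal submatrices of a positive definite matrix $X$ satisfy
\[
\det X_{A\cup B}\,\det X_{A\cap B}\le\det X_A\,\det X_B .
\]
Applying it to $t+P$ and $t+1-P$ shows that $[F_{K_{L\Pi}}(u_t)]\ge0$ for every $t>0$.

For large $t$, on the other hand, Proposition~\ref{prop:moments} gives
\[
[F_{K_{L\Pi}}(u_t)]=4\big(b_1(\theta)u_t+O(u_t^2)\big)\log L+O(1),
\]
uniformly in $t$ and $L$. By \eqref{eq:b1}, the coefficient of $\log L$ is bounded below by a positive number on some interval $[t_0,t_0+1]$. Integrating over $t$, we obtain
\[
[S_1(L\Pi\cap\bZ^2)]\ge c\log L-C .
\]
By \eqref{eq:main}, the left side equals $4a_1(\theta)\log L+O(1)$. Hence $a_1(\theta)>0$, and Theorem~\ref{thm:main} is proved. \qed

\appendix
\section{Bounds on the kernel}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Choose $\psi_\nu\in C_c^\infty(\bR^2)$ such that the periodizations of the functions $\psi_\nu(\cdot-k_\nu)$ sum to $1$. We require that $\psi_\nu=1$ near $0$, and that $\psi_\nu$ vanish near every other singular point of $q\mapsto\hat\Gamma(k_\nu+q)$. Define
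\[
\Gamma_\nu(x)=(2\pi)^{-2}\int_{\bR^2}\psi_\nu(q)\hat\Gamma(k_\nu+q)e^{\ii q\cdot x}\dd q .
\]
These functions are smooth, and they give the stated decomposition on $\bZ^2$.

Suppose that a compactly supported symbol $f$ satisfies $|\partial^{\mathbf b}f(q)|\le C_{\mathbf b}|q|^{s-|\mathbf b|}$ for some $s\ge0$. Split it smoothly into pieces supported where $|q|\asymp2^{-l}$. By integration by parts, the inverse Fourier transform of the $l$th piece is at most $C_J2^{-l(2+s)}(1+2^{-l}|x|)^{-J}$ for every $J$. Summing over $l$ bounds the inverse transform of $f$ by $C(1+|x|)^{-2-s}$.

Apply this to $q^{\mathbf b}\psi_\nu(q)\hat\Gamma(k_\nu+q)$, with $s=|\mathbf b|$, to get the derivative bounds. For the asymptotics, apply it with $s=1$ to $\psi_\nu$ times the difference in \eqref{eq:Dirac}. The transform of $\psi_\nu Z_\nu$ decays rapidly. So does that of $(1-\psi_\nu)\,\sigma\cdot M_\nu q/|M_\nu q|$ for $|x|\ge1$, since this symbol is smooth and its derivatives of high order are integrable. What remains is $W_\nu D_\nu(x)W_\nu^*$.
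\end{proof}

\end{document}
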